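\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cU}{\mathcal U}
\newcommand{\D}{\Delta}
\newcommand{\e}{\varepsilon}
\newcommand{\bv}{\mathbf v}
\newcommand{\hc}{\widehat\chi}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dlog}{dlog}
\numberwithin{equation}{section}

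\title[Openness of K-semistability in arbitrary characteristic]{Openness of K-semistability in families of Fano varieties in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that K-semistability, in its valuative form, is Zariski open in $\Q$-Gorenstein families of log Fano pairs over any Noetherian scheme. There is no restriction on the dimension $n$ or on the residue characteristics. More precisely, the minimum of the stability threshold and any constant less than $(n+1)/n$ is constructible. We also show that a stability threshold in the interval $(0,(n+1)/n)$ is computed by a divisor. Wronskians and the Frobenius map take the place of the minimal model program.
\end{abstract}

\maketitle

\begin{center}
\emph{In this paper, $k$ is an algebraically closed field of arbitrary characteristic.}
\end{center}

\section{Introduction}

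The subject of this paper is the variation of K-stability in families of Fano varieties of positive or mixed characteristic. A moduli theory for K-semistable Fano varieties requires that they form an open subset of the base of every family.

Call $(X,\D)$ a \emph{Fano pair} if $X$ is a normal projective variety, $\D$ is an effective $\Q$-divisor, and $-K_X-\D$ is $\Q$-Cartier and ample. For a prime divisor $E$ over $X$, let $A(E)$ be its log discrepancy and $S(E)$ the expected order of vanishing of $-K_X-\D$ along $E$. The \emph{stability threshold} \cite{FO18,BlJ20} is
\[
\delta(X,\D):=\max\Big\{0,\ \inf_E \frac{A(E)}{S(E)}\Big\}.
\]
It vanishes unless the pair is klt. The pair is \emph{K-semistable} if $\delta\ge1$, \emph{K-stable} if $A(E)>S(E)$ for all $E$, and \emph{uniformly K-stable} if $\delta>1$. We use these valuative definitions in every characteristic. In characteristic zero they agree with the definitions by test configurations \cite{Oda13,BHJ17,Fuj19,Li17,LXZ22}.

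In characteristic zero, Blum and Liu \cite[Theorem A]{BL22} proved that the uniformly K-stable locus of a family is open, and that the K-semistable locus is a countable intersection of open sets. The latter locus was then shown to be open by Blum, Liu and Xu \cite{BLX22} and by Xu \cite{Xu20}. Both proofs rest on the boundedness of complements \cite{Bir19} and the invariance of log plurigenera \cite{HMX13}, and so are confined to characteristic zero. We remove the hypothesis on the characteristic.

\begin{mainthm}\label{t:A}
Let $(X,\D)\to T$ be a family of Fano pairs over a Noetherian scheme. Then
\begin{itemize}
\item[(1)] $\{t\in T\mid (X_{\bar t},\D_{\bar t})\text{ is K-semistable}\}$ is open in $T$, and
\item[(2)] $\{t\in T\mid (X_{\bar t},\D_{\bar t})\text{ is K-stable}\}$ is open in $T$ and equals the uniformly K-stable locus.
\end{itemize}
\end{mainthm}

Families are defined in \S\ref{ss:fam}; over a normal base they are the usual $\Q$-Gorenstein families. The main assertion is (1). No primes are excluded, and we assume neither $F$-regularity nor the existence of log resolutions.

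Semicontinuity of $\delta$ does not suffice for (1), because the thresholds of special fibers might increase to $1$ without reaching it. The second part of the next result rules this out.

\begin{mainthm}\label{t:B}
Let $(X,\D)\to T$ be a family of $n$-dimensional Fano pairs over a Noetherian scheme. The function $t\mapsto\delta(X_{\bar t},\D_{\bar t})$ is lower semicontinuous. For every $c<(n+1)/n$, the function $t\mapsto\min\{c,\delta(X_{\bar t},\D_{\bar t})\}$ is constructible; in particular, it takes finitely many values.
\end{mainthm}

The method also produces optimal destabilizing divisors. In characteristic zero, the following theorem is due to Liu, Xu and Zhuang \cite{LXZ22}.

\begin{mainthm}\label{t:C}
If $(X,\D)$ is an $n$-dimensional Fano pair over $k$ with $0<\delta(X,\D)<(n+1)/n$, then $\delta(X,\D)=A(E)/S(E)$ for some prime divisor $E$ over $X$.
\end{mainthm}

Part of the characteristic zero theory is not recovered here. The results of \cite{LXZ22} include the endpoint $c=(n+1)/n$ in Theorem \ref{t:B} and the finite generation of the graded ring of $E$ in Theorem \ref{t:C}. We prove neither, and we do not discuss test configurations in positive characteristic.

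We end with an outline of the proof of constructibility. As in \cite{BLX22}, the plan is to put the minimizers of $A/S$ in a bounded family and to show that $S$ does not jump along it. After spreading out over $\Z$, it is enough to study minimizers in positive characteristic.
\begin{itemize}
\item[(1)] We express the bound $A(v)\le a$ by inequalities for Wronskians of sections. These make sense for filtrations and survive specialization. A filtration satisfying them is dominated by a valuation satisfying them (Proposition \ref{p:dom}).
\item[(2)] We show that some minimizer is monomial in coordinates of bounded degree (Theorem \ref{t:bounded} and Corollary \ref{c:min}). This replaces the boundedness of complements.
\item[(3)] We show that if a filtration satisfies the Wronskian inequalities of such a minimizer $v$, and dominates $v$ in one bounded degree, then its $S$-invariant is at least $S(v)$ (Theorem \ref{t:rigid}). This replaces the invariance of plurigenera.
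\end{itemize}
Sections 2--5 are preparatory, and the core of the paper is Section 6. In characteristic zero, the argument gives a proof of openness that does not use the minimal model program.

\section{Preliminaries}

\subsection{Conventions}
Let $(X,\D)$ be a Fano pair over $k$ of dimension $n\ge1$, and write $K=k(X)$ and $\delta=\delta(X,\D)$. Fix $r>0$ such that $-r(K_X+\D)$ is Cartier and very ample. Set
\[
R=\bigoplus_{m\in r\N}R_m,\qquad R_m=H^0(X,-m(K_X+\D)),\qquad N_m=\dim R_m .
\]
Degrees are always multiples of $r$, and elements of $R$ are always homogeneous. We have $N_m\sim \vol\cdot m^n/n!$, where $\vol=(-K_X-\D)^n\ge r^{-n}$. In characteristic $p>0$, the letter $q$ denotes a power of $p$.

\subsection{Families of Fano pairs}\label{ss:fam}
A \emph{family of Fano pairs} over a Noetherian scheme $T$ consists of
\begin{itemize}
\item[(1)] a flat projective morphism $\pi:X\to T$ whose geometric fibers are normal varieties of dimension $n$,
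\item[(2)] an integer $r>0$ and a line bundle $\cM$ on $X$ with $\pi$-ample inverse, and
\item[(3)] a map $\iota:\omega_{U/T}^{\otimes r}\to\cM|_U$ that is nonzero on each fiber, where $U$ is the smooth locus of $\pi$.
\end{itemize}
We define $r\D_{\bar t}$ to be the divisor of $\iota_{\bar t}$, so that $\cM_{\bar t}=\cO(r(K_{X_{\bar t}}+\D_{\bar t}))$. If $T$ is normal, $\D\ge0$ contains no fiber, and $-K_{X/T}-\D$ is $\Q$-Cartier and $\pi$-ample, one takes $\cM=\cO_X(r(K_{X/T}+\D))$.

When $T=\Spec\Lambda$, we replace $r$ by a multiple so that $\cM^{-1}$ is very ample and its positive powers have no higher cohomology. The modules $R_m(\Lambda)=H^0(X,\cM^{-m/r})$ are then finite projective and commute with base change. We write $R_m(\Lambda')$ for the base change to a $\Lambda$-algebra $\Lambda'$.

\subsection{Valuations}
Unless stated otherwise, a \emph{valuation} is a real valuation $w$ of $K$ that is trivial on $k$. It is evaluated on rational sections of a line bundle by trivializing at its center. For $s\in R_m$ we have $w(s)=\max_jw(s/b_j)$, where $(b_j)$ is any basis of $R_m$. Thus $w(s)$ depends continuously on the values of $w$ at finitely many rational functions.

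A \emph{graded valuation} is a real function $\psi$ on the nonzero elements of $R$ that vanishes on $k^\times$, is additive on products, and satisfies $\psi(s+s')\ge\min\{\psi(s),\psi(s')\}$ on each $R_m$. Then $\psi(s)=w(s)+m\varphi$ on $R_m$ for a unique valuation $w$ and real number $\varphi$. We write $\psi=w+\varphi$. Note that $m\varphi=\min_{R_m}\psi$.

\subsection{Log discrepancies}
By \emph{coordinates} we mean a separating transcendence basis $x=(x_1,\dots,x_n)$ of $K/k$. They have \emph{degree $m$} if $x_i=s_i/s_0$ with $s_0,\dots,s_n\in R_m$. Put $\dlog x=\bigwedge_i dx_i/x_i$ and $\theta_i=x_i\,\partial/\partial x_i$. Let
\[
\tau:K\to K[[z_1,\dots,z_n]],\qquad \tau(f)=\sum_\alpha D_\alpha(f)z^\alpha ,
\]
be the unique $k$-algebra map with $D_0=\mathrm{id}$ and $\tau(x_i)=x_i(1+z_i)$. Thus $D_\alpha=x^\alpha\partial^\alpha$, where $\partial^\alpha$ is the Hasse derivative.

For a rational $n$-form $\xi$, view $\xi^r$ as a rational section of $\cO(r(K_X+\D))$ and set $w(\xi)=w(\xi^r)/r$. Define
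\[
A(w):=\sup_x\big(-w(\dlog x)\big).
\]
This is the log discrepancy given by Temkin's K\"ahler seminorm \cite{Tem16}; see \cite{Can17} for an approach by Frobenius maps. Let $A_m(w)$ be the same supremum taken over coordinates of degree $m$. It is attained, by \eqref{e:bracket} below and because $w$ takes finitely many values in each degree. If $A(w)<\infty$, the \emph{defect} of $x$ is $A(w)+w(\dlog x)\ge0$. We call $x$ \emph{exact} for $w$ if the defect is zero.

\begin{lemma}\label{l:defect}
Fix coordinates $x$. For $e\ge0$, consider the condition
\begin{equation}\label{e:theta}
w(\theta_if)\ge w(f)-e\quad\text{for all $i$ and all $f\in K$}.
\end{equation}
\begin{itemize}
\item[(1)] It holds if $x$ has defect $e$. Conversely, it implies $A(w)\le -w(\dlog x)+ne$.
\item[(2)] In characteristic $p$, write $f=\sum_{0\le\beta_i<q}f_\beta^qx^\beta$. Then \eqref{e:theta} implies $w(f_\beta^qx^\beta)\ge w(f)-n(q-1)e$. This holds even if $w$ is nontrivial on $k$.
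\item[(3)] It implies $w(D_\alpha f)\ge w(f)-c_0e|\alpha|$, where $c_0=np$ in characteristic $p$ and $c_0=1$ in characteristic zero.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Replacing $x_i$ by $f$ multiplies $\dlog x$ by $\theta_if/f$, which gives the first claim. The second follows from $\dlog y=\det(\theta_iy_j/y_j)\dlog x$.

(2) For $q=p$, the projection onto $K^px^\beta$ is $\prod_i(1-(\theta_i-\beta_i)^{p-1})$. The general case follows by induction, since $(p-1)+p(q-1)=pq-1$.

(3) In characteristic zero, $D_\alpha=\prod_i\binom{\theta_i}{\alpha_i}$. In characteristic $p$, for $\alpha\ne0$ take the least $q>\max_i\alpha_i$. Then $q\le p|\alpha|$, and $D_\alpha$ acts on $K^qx^\beta$ by the integer $\binom\beta\alpha$. Now apply (2).
\end{proof}

\begin{example}\label{ex:mon}
Let $y_1,\dots,y_\mu$ be regular parameters at a smooth point $\zeta$ of a birational model of $X$. Complete them by units to \'etale coordinates $y$. For $\alpha\in\R_{>0}^\mu$, let $V_\alpha$ be the monomial valuation at $\zeta$ with weights $\alpha$. The derivations $y_i\,\partial/\partial y_i$ preserve $\cO_\zeta$ and its monomial ideals, so $y$ is exact for $V_\alpha$. The case $\mu=1$ shows that $A(\ord_E)$ is the usual log discrepancy of $E$.
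\end{example}

\begin{proposition}\label{p:approx}
Suppose $A(w)<\infty$. Given $\e>0$ and a finite set $\Phi\subset K^\times$, there is a divisorial or trivial valuation $u$ with $A(u)\le A(w)+\e$ and $|u-w|\le\e$ on $\Phi$.
\end{proposition}

\begin{proof}
Choose a rational $\rho\in(0,\e/2n)$ and coordinates $x$ whose defect $e$ satisfies $c_0e<\rho$. For a valuation $u'$, let $B_{u'}$ be the Tate algebra of series $\sum a_\alpha z^\alpha$ over the completion of $(K,u')$ with $u'(a_\alpha)+\rho|\alpha|\to\infty$. It is complete for the Gauss valuation $G_{u'}=\min_\alpha(u'(a_\alpha)+\rho|\alpha|)$. Call $f\in K^\times$ \emph{good} for $u'$ if $\tau(f)\in B_{u'}$ and $G_{u'}(\tau(f)-f)>u'(f)$. By Lemma \ref{l:defect}.3, every $f$ is good for $w$.

We claim that a given $f$ is good for all $u'$ near $w$ in the topology of pointwise convergence. Choose $P\in k[x,Y]$ with $P(x,f)=0$ and $g:=P_Y(x,f)\ne0$. Let $f_N$ be the truncation of $\tau(f)$ in degree $N$, and write
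\[
P(\tau(x),f_N+Y)=\sum_j b_jY^j,\qquad b_j\in K[z].
\]
As $N\to\infty$, each $b_j$ converges in $B_w$, with $b_0\to0$ and $b_1\to\tau(g)$. So we may choose first $\lambda$ and then $N$ such that the following inequalities hold for $u'=w$:
\begin{gather*}
\lambda>u'(f),\qquad G_{u'}(f_N-f)>u'(f),\qquad G_{u'}(b_1-g)>u'(g),\\
G_{u'}(b_j)+(j-1)\lambda>u'(g)\quad\text{for } j\ne1 .
\end{gather*}
They involve finitely many elements of $K$, so they hold for $u'$ near $w$. For such $u'$, the map $Y\mapsto Y-g^{-1}\sum b_jY^j$ is a contraction of $\{Y\in B_{u'}\mid G_{u'}(Y)\ge\lambda,\ Y(0)=0\}$. If $Y$ is its fixed point, then $f_N+Y$ is a root of $P(\tau(x),\cdot)$ with constant term $f$. Since $g\ne0$, the only such root is $\tau(f)$. The claim follows.

Enlarge $\Phi$ so that it contains the $x_i$, generates $K$, and contains finitely many functions whose values determine the value of $\dlog x$. The $\Q$-valued divisorial or trivial valuations are dense among all valuations \cite[Theorem 2.14]{BoJ22}. Choose such a $u'$ close to $w$ for which all elements of $\Phi$ are good. The ring $\tau^{-1}(B_{u'})$ has fraction field $K$, so $u:=G_{u'}\circ\tau$ extends to a valuation of $K$. It agrees with $u'$ on $\Phi$. Since $\tau(\theta_if)=(1+z_i)\partial_{z_i}\tau(f)$, it satisfies \eqref{e:theta} with $e=\rho$. Hence $A(u)\le-u(\dlog x)+n\rho\le A(w)+\e$ if $u'$ is close enough to $w$.

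Finally, $G_{u'}$ is a $\Q$-valued Abhyankar valuation of $K(z)/k$. By the Abhyankar inequality, so is its restriction to $\tau(k(x))$. Thus $u$ is $\Q$-valued and Abhyankar on $k(x)$, and therefore on the finite extension $K$. So $u$ is divisorial or trivial; see \cite[\S1.3]{BHJ17}.
\end{proof}

\section{Filtrations}

\subsection{Jumping numbers}
A \emph{filtration} is a function $\chi$ on the elements of $R$, with $\chi(0)=\infty$, such that
\begin{equation}\label{e:filt}
\chi(s+s')\ge\min\{\chi(s),\chi(s')\},\qquad \chi(ss')\ge\chi(s)+\chi(s'),
\end{equation}
and $0\le\chi\le Cm$ on $R_m\setminus0$ for some $C$. The least such $C$ is denoted by $T(\chi)$. A valuation has \emph{linear growth} if it is a filtration; divisorial valuations do.

A basis $(b_j)$ of $R_m$ is \emph{adapted} to $\chi$ if $\chi(\sum c_jb_j)=\min_{c_j\ne0}\chi(b_j)$. The $\chi(b_j)$ are then the \emph{jumping numbers}, and
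\[
S_m(\chi):=\frac1{mN_m}\sum_j\chi(b_j).
\]
This is the maximum of the right side over all bases. Set $S(\chi)=\limsup_m S_m(\chi)$. We use the same notation for graded valuations, so $S(w+\varphi)=S(w)+\varphi$ and $S(\ord_E)=S(E)$. We also put $A(w+\varphi):=A(w)+\varphi$.

The \emph{homogenization} $\hc(s)=\lim_j\chi(s^j)/j$ is a filtration with $\hc\ge\chi$; see \cite[\S1.3.2]{BGR84}.

\begin{lemma}\label{l:okounkov}
\leavevmode
\begin{itemize}
\item[(1)] For a filtration $\chi$, the distribution of the numbers $\chi(b_j)/m$ converges as $m\to\infty$, and $\hc$ has the same limit distribution. In particular, $S_m(\chi)\to S(\chi)=S(\hc)$.
\item[(2)] For $\e>0$ and $m\gg0$, we have $S_m(\chi)\le(1+\e)S(\chi)$ for all filtrations $\chi$.
\end{itemize}
\end{lemma}

\begin{proof}
We recall the standard argument, which is independent of the characteristic. Fix a flag valuation $\nu$, with Okounkov body $\Sigma$. Let $G$ be the least upper semicontinuous concave function on $\Sigma$ with $G(\nu(s)/m)\ge\chi(s)/m$ for all nonzero $s\in R_m$. By \cite[Theorem 1.11]{BC11}, the limit distribution is the image under $G$ of normalized Lebesgue measure. Replacing $s$ by its powers shows that $\hc$ defines the same $G$. This proves (1).

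Statement (2) is \cite[Corollary 2.10]{BlJ20}. Indeed, $S_m(\chi)$ is at most the average of $G$ over $\nu(R_m\setminus0)/m$, and these sets equidistribute in $\Sigma$. Concavity gives $0\le G\le(n+1)S(\chi)$, and uniformly bounded concave functions are equicontinuous on compact subsets of the interior of $\Sigma$.
\end{proof}

\subsection{Wronskians}
For $j\ge1$, set $N=\binom{n+j}{n}$ and $M=jN/(n+1)$. On a smooth scheme of relative dimension $n$, the bundle of $j$-jets of functions has graded pieces $\mathrm{Sym}^i\Omega^1$ for $0\le i\le j$. So it has rank $N$ and determinant $\omega^{\otimes M}$. The determinant of the jets of $N$ functions is their \emph{Wronskian}. In coordinates,
\begin{equation}\label{e:wr}
W_j(f_1,\dots,f_N)=\det(D_\alpha f_i)_{|\alpha|\le j,\ i\le N}\cdot(\dlog x)^M .
\end{equation}
Multiplying all $f_i$ by $g$ multiplies $W_j$ by $g^N$. Hence $W_j$ is defined on sections of a line bundle.

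Take $r$ Wronskians of elements of $R_m$, multiply them, and apply $\iota$. By normality, the result extends to an element of $R_{r(Nm-M)}$. This multilinear operation is also defined in families, by \cite[19.9.8]{EGA}, and commutes with base change. We write
\[
[s_1,\dots,s_N]_j:=W_j(s_1,\dots,s_N)^r\in R_{r(Nm-M)},
\]
and $[s]:=[s_0,\dots,s_n]_1$. If $x_i=s_i/s_0$, then $W_1(s)=\pm s_0\cdots s_n\dlog x$. When $[s]\ne0$, a graded valuation $\psi=w+\varphi$ therefore satisfies
\begin{equation}\label{e:bracket}
\sum_{i=0}^n\psi(s_i)-\frac1r\psi([s])=-w(\dlog x)+\varphi .
\end{equation}

The $N$ monomials $s^\gamma$ of degree $j$ in $s_0,\dots,s_n$ satisfy
\begin{equation}\label{e:veronese}
\big[(s^\gamma)_{|\gamma|=j}\big]_j=\pm[s]^M .
\end{equation}
To see this, divide by $s_0$, and write the jet of $f_i=s_i/s_0$ as $f_i+\epsilon_i$. A unitriangular change of columns replaces the jets of the monomials in the $f_i$ by the monomials in the $\epsilon_i$. The resulting matrix is block triangular, and its diagonal blocks are the symmetric powers of the Jacobian matrix.

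\subsection{Admissible filtrations}
\begin{definition}
A filtration $\chi$ is \emph{$a$-admissible} if, for all $j$, $m$ and $s_1,\dots,s_N\in R_m$,
\begin{equation}\label{e:adm}
\frac1r\chi([s_1,\dots,s_N]_j)\ge\sum_i\chi(s_i)-Ma .
\end{equation}
\end{definition}

A valuation $w$ with $A(w)<\infty$ satisfies \eqref{e:adm} with $a=A(w)$. This follows from \eqref{e:wr} and Lemma \ref{l:defect}.3 on letting the defect of $x$ tend to zero. The next result is a converse.

\begin{proposition}\label{p:dom}
Let $\chi$ be $a$-admissible. Let $g\in R$ be a nonzero element of positive degree that vanishes on $\mathrm{Sing}(X)\cup\mathrm{Supp}(\D)$. There is a graded valuation $\psi\ge\hc$ with $\psi(g)=\hc(g)$ and $A(\psi)\le a$.
\end{proposition}

\begin{proof}
We first show that $\psi=\hc$ satisfies
\begin{equation}\label{e:first}
\frac1r\psi([s])\ge\sum_{i=0}^n\psi(s_i)-a\qquad\text{for all }s_0,\dots,s_n\in R_m.
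\end{equation}
Assume the $s_i$ are nonzero. Given $\e>0$, choose $C$ with $\chi(s_i^b)\ge b(\hc(s_i)-\e)-C$ for all $i$ and all $b\ge0$. Since $\sum_{|\gamma|=j}\gamma_i=M$, formulas \eqref{e:veronese} and \eqref{e:adm} give
\[
\frac Mr\hc([s])\ge M\sum_i(\hc(s_i)-\e)-(n+1)NC-Ma .
\]
Divide by $M$ and let $j\to\infty$, so that $N/M\to0$. Then let $\e\to0$.

Next we use the smoothing procedure of \cite[\S1.3.2]{BGR84}. Consider the functions $\psi\ge\hc$, with values in $[0,\infty]$, that satisfy \eqref{e:filt}, \eqref{e:first}, $\psi(1)=0$ and $\psi(s^b)=b\psi(s)$ for $b\ge1$. If $\psi(f)<\infty$, the increasing limit
\[
\psi_f(s):=\lim_{b\to\infty}\big(\psi(f^bs)-b\psi(f)\big)\ge\psi(s)
\]
is again such a function. Here \eqref{e:first} is preserved because $[f^bs_0,\dots,f^bs_n]=f^{r(n+1)b}[s]$. We have $\psi_f(fs)=\psi(f)+\psi_f(s)$ for all $s$.

Impose also the condition $\psi(gs)=\hc(g)+\psi(s)$ for all $s$. The resulting class contains $\hc_g$. It is stable under $\psi\mapsto\psi_f$ and under suprema of chains. A maximal element $\psi$ equals $\psi_f$ whenever $\psi(f)<\infty$, so it is additive on products.

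The elements with $\psi=\infty$ generate a homogeneous prime ideal not containing $g$. It defines a smooth point $\zeta\in X\setminus\mathrm{Supp}(\D)$. Suppose $\zeta$ is not the generic point. As $k$ is perfect, there are \'etale coordinates $s_i/s_0$ at $\zeta$ with $s_0(\zeta)\ne0$ and $s_1(\zeta)=0$. Then $[s]$ does not vanish at $\zeta$. So the left side of \eqref{e:first} is finite and the right side is infinite, a contradiction. Hence $\psi$ is a graded valuation, and $A(\psi)\le a$ by \eqref{e:bracket}.
\end{proof}

\section{Thresholds}

\subsection{The stability threshold and arbitrary valuations}
\begin{proposition}\label{p:AS}
If $\delta>0$, then $A(w)\ge\delta S(w)$ for every valuation $w$.
\end{proposition}

\begin{proof}
Assume $A(w)<\infty$. Let $\e$ and $m$ be as in Lemma \ref{l:okounkov}.2, and let $(b_j)$ be a basis of $R_m$ adapted to $w$. Every divisorial or trivial $u$ satisfies $(1+\e)A(u)\ge\delta\sum_ju(b_j)/(mN_m)$. Proposition \ref{p:approx} gives $(1+\e)A(w)\ge\delta S_m(w)$. Let $m\to\infty$ and then $\e\to0$.
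\end{proof}

\begin{lemma}\label{l:gain}
Let $v$ be a valuation of linear growth and $\psi\ge v$ a graded valuation. For $0\ne g\in R_d$ with $d>0$,
\[
\psi(g)-v(g)\le(n+1)\,d\,\big(S(\psi)-S(v)\big).
\]
\end{lemma}

\begin{proof}
Choose a basis of $R_m$ adapted to $v$ and compatible with the flag $(g^jR_{m-jd})_j$. On $g^jR_{m-jd}$ we have $\psi-v\ge j(\psi(g)-v(g))$. Summing over the basis gives
\[
mN_m(S_m(\psi)-S_m(v))\ge(\psi(g)-v(g))\sum_{j\ge1}N_{m-jd}.
\]
The last sum is asymptotic to $mN_m/((n+1)d)$.
\end{proof}

Taking $v$ trivial gives $T(w)\le(n+1)S(w)$. Hence, if $\delta>0$, every valuation with $A(w)<\infty$ has linear growth.

The bound $(n+1)/n$ enters through the following inequality. Set
\[
\kappa(X,\D):=\min\{\delta,\ n+1-n\delta\},
\]
which is positive exactly when $0<\delta<(n+1)/n$.

\begin{proposition}\label{p:key}
Assume $\kappa(X,\D)\ge\kappa>0$. Let $v$ be a valuation of linear growth and $\psi\ge v$ a graded valuation with $A(\psi)<\infty$. Then
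\[
A(\psi)-\delta S(v)\ge\kappa\,\big(S(\psi)-S(v)\big).
\]
\end{proposition}

\begin{proof}
Write $\psi=w+\varphi$ and $D=S(\psi)-S(v)$. Lemma \ref{l:gain}, applied to $g\in R_r$ with $v(g)=0$, gives $0\le\varphi\le(n+1)D$. By Proposition \ref{p:AS},
\[
A(\psi)\ge\delta S(w)+\varphi=\delta S(v)+\delta D+(1-\delta)\varphi .
\]
The sum of the last two terms is at least $\delta D$ if $\delta\le1$, and at least $(n+1-n\delta)D$ if $\delta\ge1$.
\end{proof}

\subsection{Specialization}\label{ss:spec}
Consider a family of Fano pairs over $\Spec\Lambda$. Let $O$ be a valuation ring over $\Lambda$ with algebraically closed fraction field $F$ and residue field $k$. Call $s\in R_m(O)$ \emph{primitive} if its reduction $\bar s$ is nonzero.

Let $u$ be a function on $R(F)$ that has the properties of a graded valuation, except that it need not vanish on $F^\times$. Assume that $u\ge0$ on $R(O)$, that $u\le Cm$ on the primitive elements of $R_m(O)$, and that $u$ satisfies \eqref{e:adm}. Its \emph{reduction} is
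\[
\chi(\bar s):=\sup\{u(s)\mid s\in R_m(O)\text{ lifts }\bar s\}.
\]
Sums, products and Wronskians commute with reduction, so $\chi$ is an $a$-admissible filtration of $R(k)$. If $u$ vanishes on $F^\times$, then $\chi$ and $u$ have the same jumping numbers. Indeed, each subspace $\{u\ge\lambda\}$ of $R_m(F)$ meets $R_m(O)$ in a direct summand of the same rank.

\begin{proposition}\label{p:spec}
We have $\delta(X_F,\D_F)\ge\delta(X_k,\D_k)$. Moreover, $\delta$ is invariant under extensions of algebraically closed fields.
\end{proposition}

\begin{proof}
We may assume $\delta:=\delta(X_k,\D_k)>0$. Let $v$ be a divisorial valuation on $X_F$, with reduction $\chi$. Fix $\e>0$ and an element $g\in R(k)$ as in Proposition \ref{p:dom}.

The limit distribution of $v$ is not supported in $[\e,\infty)$. To see this, take $\sigma\in R_r(F)$ with $v(\sigma)=0$. For a small constant $c>0$ and $j\sim cm$, the space $\sigma^{(m-j)/r}R_j(F)$ has dimension asymptotic to $c^nN_m$, and $v\le\e m/2$ on its nonzero elements.

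By Lemma \ref{l:okounkov}.1, $\hc$ has the same limit distribution as $v$. The multiples of $g$ have codimension $o(N_m)$ in $R_m(k)$. So some multiple $g'$ of $g$ satisfies $\hc(g')<\e\deg g'$. Proposition \ref{p:dom}, applied to $g'$, gives $\psi=w+\varphi\ge\chi$ with $0\le\varphi<\e$ and $A(\psi)\le A(v)$. Thus
\[
A(v)\ge A(w)\ge\delta S(w)\ge\delta(S(v)-\e),
\]
and the inequality follows.

For an extension $k\subset F$, the identity of $k$ extends to a place of $F$ with residue field $k$. Hence $\delta(X_F,\D_F)\ge\delta(X,\D)$. The reverse inequality holds because base change of a divisor preserves $A$ and $S$.
\end{proof}

\section{Convergence results}

The aim of this section is to take limits of valuations without losing control of $S$. In \cite{BlJ20,BL22} this is done with multiplier ideals. We use the Frobenius map instead.

\subsection{Frobenius decompositions}
\begin{lemma}\label{l:frob}
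Assume $\operatorname{char}k=p>0$, and let $x_i=s_i/s_0$ be coordinates of degree $l$. Put
\[
h:=(s_0^ns_1\cdots s_n[s])^{3n}\in R_d,
\]
where $d$ depends only on $n,r,l$. Then $hx_i^{\pm n}\in R_d$, and every $f\in R_{qm}$ has a unique expansion
\[
h^qf=\sum_{0\le\beta_i<q}f_\beta^qx^\beta,\qquad f_\beta\in R_{m+d}.
\]
If $x$ has defect $e$ for a valuation $v$, then $v(f_\beta^qx^\beta)\ge v(h^qf)-nqe$ and $v(f_\beta)\ge v(f)/q-ne$.
\end{lemma}

\begin{proof}
The first assertion is clear. Write $f=\sum g_\beta^qx^\beta$, with $g_\beta$ rational sections of $-m(K_X+\D)$. Let $P\subset X$ be a prime divisor and set $b=\ord_P(h)/3n\in\N$.

If $b=0$, then $x$ is an \'etale coordinate system at $P$. The $x^\beta$ then form a basis of $\cO_P$ over $\cO_P^q$, so $g_\beta$ is regular at $P$. Suppose $b\ge1$. The defect of $x$ for $\ord_P$ is one plus the order of the form $\dlog x$ along $P$, so it is at most $1+b\le2b$. Also $\ord_P(x^\beta)\le qb$. Lemma \ref{l:defect}.2 gives $\ord_P(g_\beta)\ge-(2n+1)b\ge-\ord_P(h)$. Thus $f_\beta=hg_\beta$ is regular.

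The first inequality for $v$ is Lemma \ref{l:defect}.2. The second follows from it, since $nv(x_i)\le v(h)$ implies $v(x^\beta)\le qv(h)$.
\end{proof}

\subsection{Limits of valuations}
We phrase the generic limit construction of \cite{BlJ20} with ultraproducts, as in \cite{dFM09}. Fix a family of Fano pairs over $\Spec\Lambda$ and an ultrafilter $\cU$ on a set $I$. Let $(k_i)_{i\in I}$ be algebraically closed fields over $\Lambda$, of positive and possibly varying characteristic. The field $\Omega=\prod k_i/\cU$ is algebraically closed. We have $R_m(\Omega)=\prod R_m(k_i)/\cU$, compatibly with products and Wronskians.

\begin{proposition}\label{p:limit}
Let $v_i$ be valuations on $X_{k_i}$ with $T(v_i)=1$ and $A(v_i)$ bounded above. There is a valuation $w$ on $X_\Omega$ such that, for all $m$,
\[
A(w)\le\lim_\cU A(v_i),\qquad A_m(w)\ge\lim_\cU A_m(v_i),\qquad S(w)\ge\lim_\cU S(v_i)\ge\frac1{n+1}.
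\]
\end{proposition}

\begin{proof}
For nonzero $s=(s_i)\in R_m(\Omega)$, set $w(s)=\lim_\cU v_i(s_i)\in[0,m]$. This is a graded valuation with minimum $0$ on $R_r(\Omega)$, hence a valuation. The first two inequalities follow from \eqref{e:bracket}. Taking ultraproducts of adapted bases gives $S_m(w)\ge\lim_\cU S_m(v_i)$.

By very ampleness, $X_{k_i}$ has coordinates of degree $r$. By \eqref{e:bracket}, their defect for $v_i$ is at most $A(v_i)+(n+1)r$, hence at most a constant $e$. The map $f\mapsto(f_\beta)$ of Lemma \ref{l:frob} is injective and semilinear over the perfect field $k_i$. Therefore
\[
\dim\{f\in R_{qm}(k_i)\mid v_i(f)\ge q\lambda\}\le q^n\dim\{f\in R_{m+d}(k_i)\mid v_i(f)\ge\lambda-ne\}.
\]
Integrate over $\lambda>0$, divide by $q^n$, and let $q\to\infty$. This gives
\[
S(v_i)\le\frac{N_{m+d}}{\vol\cdot m^n/n!}\cdot\frac{(m+d)S_{m+d}(v_i)+ne}{m}.
\]
Take the limit along $\cU$ and then let $m\to\infty$. We obtain $\lim_\cU S(v_i)\le S(w)$. Finally, $S(v_i)\ge T(v_i)/(n+1)$.
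\end{proof}

\section{Boundedness results}

In this section, $\operatorname{char}k=p>0$ and $\kappa(X,\D)\ge\kappa>0$. A constant is called \emph{uniform} if it depends only on $n$, $r$ and $\kappa$; in particular, it does not depend on $p$. A \emph{minimizer} is a nontrivial valuation with $A(v)=\delta S(v)<\infty$. We prove the following three statements.

\begin{theorem}\label{t:bounded}
There are uniform constants $l$ and $C$ such that every divisorial valuation $v$ satisfies
\[
A(v)-A_l(v)\le C\big(A(v)-\delta S(v)\big).
\]
\end{theorem}

\begin{corollary}\label{c:min}
After an extension of $k$, there is a minimizer that has exact coordinates of degree $l$.
\end{corollary}

\begin{theorem}\label{t:rigid}
There is a uniform $m$ with the following property. Let $v$ be a minimizer with exact coordinates of degree $l$. If $\chi$ is an $A(v)$-admissible filtration with $\chi\ge v$ on $R_m$, then $S(\chi)\ge S(v)$.
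\end{theorem}

\subsection{Coordinates of bounded degree}
Exact coordinates for $v$ determine a non-Archimedean polydisc on which all sections converge. We shrink the polydisc slightly. Proposition \ref{p:key} bounds the resulting change in the size of a section, and so bounds the degree of its leading term. The leading terms then fill a convex body of bounded shape, and the Cartier operator turns its interior lattice points into sections. The last two steps are related to the use of $\alpha$-invariants in \cite{Jia20} and of the trace of Frobenius in \cite{MS14}.

\begin{proof}[Proof of Theorem \ref{t:bounded}]
Fix $\rho>A(v)-\delta S(v)\ge0$. Choose exact coordinates $x$ for $v$, of any degree, and $\sigma\in R_r$ with $v(\sigma)=0$. We identify $s\in R_m$ with the function $s/\sigma^{m/r}$.

Let $F$ be an algebraic closure of $K$, and extend $v$ to $F$. Let $O$ be the valuation ring and $k'$ its residue field. On $R_m(F)=R_m\otimes_kF$ define
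\[
u_0\Big(\sum b_j\otimes c_j\Big)=\min_j\big(v(b_j)+v(c_j)\big),
\]
where $(b_j)$ is a basis of $R_m$ adapted to $v$. Since $k$ is algebraically closed, $\mathrm{gr}_vR\otimes_k\mathrm{gr}_vF$ is a domain. So $u_0$ is additive on products.

Extend $\tau$ linearly to $\tau:K\otimes_kF\to F[[z]]$. This is Taylor expansion on $X_F$ at the $F$-point $P$ given by $K\subset F$, in the coordinates $z_i=x_i/x_i(P)-1$. In particular, it is injective. Write $\tau(f)=\sum a_\alpha z^\alpha$. By Lemma \ref{l:defect}.3, the $v(a_\alpha)$ are bounded below, and $v(a_\alpha)\ge u_0(f)$ if $f\in R_m(F)$. Let
\[
(u(f),\nu(f)):=\min_\alpha\big(v(a_\alpha)+\rho|\alpha|,\ \alpha\big)\in\R\times\Z^n
\]
in the lexicographic order. This extends to a valuation of $F(X_F)$. We have $u=v$ on $K\otimes1$ and on $F$, and
\begin{equation}\label{e:uu0}
u(f)\ge u_0(f)+\rho|\nu(f)|\qquad\text{for }0\ne f\in R_m(F).
\end{equation}

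\emph{Step 1. The module $R_m(O)$ has a basis $(b_j')$ on which $\nu$ takes distinct values.} Start with any basis, pick a member $b'$ with least $u$, and let $\alpha=\nu(b')$. The coefficient of $z^\alpha$ in each other member is an $O$-multiple of the one in $b'$. Clear these coefficients by subtracting multiples of $b'$, and repeat with the remaining members.

The resulting basis is \emph{orthogonal} for $u$, that is, $u(\sum c_jb'_j)=\min_j u(c_jb_j')$ for $c_j\in F$. In particular, $u$ is bounded on the primitive elements of each fixed degree.

\emph{Step 2. The reduction of $u$.} We check the hypotheses of \S\ref{ss:spec} for the constant family over $O$. By \eqref{e:uu0}, $u\ge0$ on $R(O)$. The $F$-linear extension of $D_\alpha$ is $(1+z)^\alpha\partial_z^\alpha$, so it lowers $u$ by at most $\rho|\alpha|$. Since $\sum_{|\alpha|\le j}|\alpha|=nM$, formula \eqref{e:wr} shows that $u$ satisfies \eqref{e:adm} with $a=A(v)+n\rho$.

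For linear growth, let $f\in R_{qr}(O)$ be primitive. As $O$ is perfect, Lemma \ref{l:frob} gives $h^qf=\sum f_\beta^qx^\beta$ with $f_\beta\in R_{r+d}(O)$, and some $f_\beta$ is primitive. Lemma \ref{l:defect}.2, with $e=\rho$, gives $u(f)\le q(u(f_\beta)+n\rho)$. This is $O(q)$ by Step 1. Other degrees are handled by multiplying by a power of $\sigma$. The constant obtained here need not be uniform.

Thus $u$ reduces to an $(A(v)+n\rho)$-admissible filtration $\chi$ of $R(k')$. By \eqref{e:uu0}, $\chi$ dominates the base change of $v$ to $X_{k'}$. This base change preserves $A(v)$, $S(v)$ and $\delta$. Applying Proposition \ref{p:key} to a graded valuation $\psi\ge\chi$ given by Proposition \ref{p:dom}, we get
\begin{equation}\label{e:Schi}
S(\chi)-S(v)\le\frac{A(v)+n\rho-\delta S(v)}{\kappa}\le\frac{(n+1)\rho}\kappa .
\end{equation}

\emph{Step 3. With $C_1=(n+1)^2/\kappa$, every nonzero $g\in R_b(F)$, $b>0$, satisfies}
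\begin{equation}\label{e:Tbound}
u(g)-u_0(g)\le C_1b\rho\qquad\text{and}\qquad|\nu(g)|\le C_1b .
\end{equation}
We argue as in Lemma \ref{l:gain}. By Gaussian elimination, $R_m(F)$ has a $u_0$-orthogonal basis $(f_j)$ compatible with the flag $(g^iR_{m-ib}(F))_i$. Let $\lambda$ be the valuation of its determinant with respect to a basis of $R_m(O)$. Expanding this determinant in the orthogonal bases $(b_j)$ and $(b_j')$ gives
\[
\sum_ju_0(f_j)=mN_mS_m(v)+\lambda,\qquad \sum_ju(f_j)\le\sum_ju(b_j')+\lambda\le mN_mS_m(\chi)+\lambda .
\]
The first relation is an equality because both $(f_j)$ and $(b_j)$ are $u_0$-orthogonal. On the other hand, $u\ge u_0$ gives
\[
\sum_j(u-u_0)(f_j)\ge(u-u_0)(g)\sum_{i\ge1}N_{m-ib}.
\]
Letting $m\to\infty$, we find $(u-u_0)(g)\le(n+1)b(S(\chi)-S(v))$. Now \eqref{e:Tbound} follows from \eqref{e:Schi} and \eqref{e:uu0}.

\emph{Step 4. For a uniform $l$, there are $s_0,\dots,s_n\in R_l(F)$ with $\nu(s_i/s_0)=\nu(z_i)$ for $1\le i\le n$.} The sets $\Gamma_m=\nu(R_m(F)\setminus0)$ form a graded semigroup. It generates the group $r\Z\times\Z^n$, since $\nu(\sigma)=0$ and each $z_i$ is a ratio of sections. Let $\Sigma$ be the closure of $\bigcup_m\Gamma_m/m$. This convex set lies in $[0,C_1]^n$ by Step 3. By Step 1, $\#\Gamma_m\ge N_m$, so its volume is at least $r^{-n}/n!$. It therefore contains a ball of uniform radius. So for a uniform $l_0\in r\N$, the interior of $l_0\Sigma$ contains lattice points $\gamma_0$ and $\gamma_i=\gamma_0+\nu(z_i)$, $1\le i\le n$.

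We use the following theorem of Khovanskii \cite[Theorem 1.6]{KK12}: if $Q$ is a compact subset of the interior of $\Sigma$, then $mQ\cap\Z^n\subset\Gamma_m$ for $m\gg0$.

Let $H_m=H^0(X_F,K_X-m(K_X+\D))$. For nonzero $\xi=f\sigma^{m/r}\dlog z\in H_m$, put $\nu(\xi)=\nu(f)$. Fix a nonzero $W\in H_{(n+1)r}$, for instance a first Wronskian of sections in $R_r$. For $q\gg0$, Khovanskii's theorem gives $g_i\in R_{ql_0-(n+1)r}(F)$ with $\nu(g_iW)=q\gamma_i$.

The iterated Cartier operator of the normal variety $X_F$ maps $H_{ql_0}$ to $H_{l_0}$ by
\[
\Big(\sum_{0\le\beta_j<q}f_\beta^qz^\beta\Big)\sigma^{ql_0/r}\dlog z\longmapsto f_0\,\sigma^{l_0/r}\dlog z .
\]
The values of $\nu$ on the nonzero summands are distinct modulo $q$. So if the sum has $\nu=q\gamma_i$, its leading summand is $f_0^q$. Hence the image $\xi_i$ of $g_iW$ satisfies $\nu(\xi_i)=\gamma_i$. The sections $s_i=\xi_iW^{r-1}$ lie in $R_l(F)$ for $l=l_0+(r-1)(n+1)r-r$, and they have the required property.

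\emph{Step 5. Conclusion.} Put $y_i=s_i/s_0$. Then $y_i=c_iz_i(1+\epsilon_i)$ with $c_i\in F^\times$ and $(u,\nu)(\epsilon_i)>0$. The derivations $z_j\partial_{z_j}$ do not lower $(u,\nu)$, so $u(\dlog y/\dlog z)=0$. Also $\dlog z=\prod_i(1+z_i^{-1})\dlog x$. The multilinear expression $J=W_1/\dlog x$ therefore satisfies
\[
u(J(s_0,\dots,s_n))=\sum_iu(s_i)-n\rho .
\]
For $t_0,\dots,t_n\in R_l$, the exactness of $x$ and the definition of $A_l$ give
\[
v(J(t_0,\dots,t_n))\ge\sum_iv(t_i)+A(v)-A_l(v).
\]
Expanding each $s_i$ in a basis of $R_l$ adapted to $v$, we deduce that
\[
u(J(s_0,\dots,s_n))\ge\sum_iu_0(s_i)+A(v)-A_l(v).
\]
By \eqref{e:Tbound}, $A(v)-A_l(v)\le(n+1)lC_1\rho$. Let $\rho$ decrease to $A(v)-\delta S(v)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:min}]
Choose divisorial valuations $v_i$, $i\in\N$, with $T(v_i)=1$ and $A(v_i)/S(v_i)\to\delta$. Theorem \ref{t:bounded} gives $A(v_i)-A_l(v_i)\to0$. Apply Proposition \ref{p:limit} with a nonprincipal ultrafilter. The limit $w$ is nontrivial, and it satisfies $A(w)\le\delta S(w)$ and $A_l(w)\ge A(w)$. It is a minimizer by Propositions \ref{p:AS} and \ref{p:spec}.
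\end{proof}

\subsection{Rigidity of minimizers}
\begin{proof}[Proof of Theorem \ref{t:rigid}]
Let $x$ be exact coordinates for $v$ of degree $l$, and let $h\in R_d$ be as in Lemma \ref{l:frob}. The degree $d$ is uniform. Choose a multiple $m$ of $d$ with
\begin{equation}\label{e:m}
m-d>2(n+1)d/\kappa .
\end{equation}
We claim that a graded valuation $\psi=w+\varphi$ with $A(\psi)\le A(v)$ and $\psi\ge v$ on $R_m$ satisfies $\psi\ge v$ in all degrees.

Taking powers shows that $\psi\ge v$ on $R_d$. So $t:=\psi(h)-v(h)\ge0$. Since $hx_i^n\in R_d$, we have $w(x_i)-v(x_i)\ge-t/n$. For $f\in R_{q(m-d)}$, write $h^qf=\sum f_\beta^qx^\beta$ with $f_\beta\in R_m$. As $x$ is exact, Lemma \ref{l:frob} gives
\[
\psi(h^qf)\ge\min_\beta\psi(f_\beta^qx^\beta)\ge\min_\beta v(f_\beta^qx^\beta)-qt\ge v(h^qf)-qt .
\]
Thus $\psi(f)\ge v(f)-2qt$.

Now fix nonzero $s\in R_j$, $j>0$, and $\sigma\in R_r$. Write $q(m-d)=aj+b$ with $0\le b<j$, take $f=s^a\sigma^{b/r}$, and let $q\to\infty$. We obtain
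\[
\psi+\e\ge v,\qquad\text{where }\e:=\frac{2t}{m-d}.
\]
Since $A(v)=\delta S(v)$, Proposition \ref{p:key} and Lemma \ref{l:gain} yield
\[
\frac{2t}{m-d}\ge A(\psi+\e)-\delta S(v)\ge\kappa\big(S(\psi+\e)-S(v)\big)\ge\frac{\kappa t}{(n+1)d}.
\]
By \eqref{e:m}, $t=0$. Hence $\e=0$, and the claim holds.

Fix $g$ as in Proposition \ref{p:dom}. For each nonzero multiple $g'$ of $g$, that proposition gives $\psi\ge\chi$ with $\psi(g')=\hc(g')$ and $A(\psi)\le A(v)$. By the claim, $\hc(g')\ge v(g')$. The multiples of $g$ have codimension $o(N_j)$ in $R_j$, so $S(\chi)=S(\hc)\ge S(v)$.
\end{proof}

\section{Constructibility results}

\subsection{Monomialization}
We need the following theorem of Knaf and Kuhlmann \cite[Theorem 1.1]{KK05}. Let $\bv$ be an Abhyankar valuation, of any rank, of a function field over $k$. Fix finitely many nonzero elements of its valuation ring. Then $\bv$ is centered at a smooth point of some model, at which each of these elements is a unit times a monomial in a fixed regular system of parameters.

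\begin{lemma}\label{l:mono}
Let $\bv$ be a nontrivial valuation of $K/k$ with values in an ordered abelian group. Let $x_i=s_i/s_0$ be coordinates such that
\begin{itemize}
\item[(a)] $\bv(\sum c_\beta x^\beta)=\min_{c_\beta\ne0}\bv(x^\beta)$ on $k[x]$, and
\item[(b)] $\bv(\dlog y/\dlog x)\ge0$ for all coordinates $y$.
\end{itemize}
Let $\Phi$ be a finite set of nonzero elements of $R$. Then $\bv$ is centered at a smooth point $\zeta$ of some model, with regular parameters $y_1,\dots,y_\mu$, such that the following hold for every $\alpha\in\R_{>0}^\mu$.
\begin{itemize}
\item[(1)] For $f\in\Phi$, there are $a_j(f)\in\N$, independent of $\alpha$, with $\bv(f)=\sum_ja_j(f)\bv(y_j)$ and $V_\alpha(f)=\sum_ja_j(f)\alpha_j$.
\item[(2)] The coordinates $x$ are exact for $V_\alpha$.
\end{itemize}
The assertions about $V_\alpha$ remain true after any extension of $k$.
\end{lemma}

\begin{proof}
By (a), $\bv$ is Abhyankar on $k(x)$, and hence on $K$. Choose $\sigma\in R_r$ with $\bv(\sigma)=0$. Enlarge $\Phi$ to contain $s_0,\dots,s_n$ and a basis of $R_r$. Monomialize the functions $f/\sigma^{\deg(f)/r}$, $f\in\Phi$. Then $V_\alpha(\sigma)=0$, and (1) follows.

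Complete the parameters to coordinates $y$ as in Example \ref{ex:mon}. Each $x_i$ is a unit times a Laurent monomial, so $\dlog x/\dlog y\in\cO_\zeta$. By (b), this function is a unit. Since $y$ is exact for $V_\alpha$, so is $x$. Units and regular parameters remain so after base change, which gives the last assertion.
\end{proof}

In positive characteristic, exact coordinates for a real valuation satisfy (a), by Lemma \ref{l:defect}.2 with $q\gg0$. They satisfy (b) by definition.

\subsection{Constructibility of the stability threshold}
Write $\delta(t)=\delta(X_{\bar t},\D_{\bar t})$. By Proposition \ref{p:spec}, this does not depend on the choice of geometric point, and $\delta(t)\le\delta(t')$ if $t$ is a specialization of $t'$.

\begin{proposition}\label{p:generic}
Let $T=\Spec\Lambda$ be integral and of finite type over $\Z$, with generic point $\eta$. Let $I$ be a dense set of closed points of $T$.
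\begin{itemize}
\item[(1)] We have $\delta(\eta)\le\sup_{i\in I}\delta(i)$.
\item[(2)] If $\sup_{i\in I}\delta(i)<(n+1)/n$, then $\delta(\eta)=\delta(i)$ for some $i\in I$.
\end{itemize}
\end{proposition}

\begin{proof}
Both statements are clear if $\delta(\eta)=0$, so assume $\delta(\eta)>0$. Choose an ultrafilter $\cU$ on $I$ containing $I\cap T'$ for every nonempty open $T'\subset T$. The points of $I$ have finite residue fields. For any algebraically closed extensions $k_i$ of these fields, $\Lambda$ injects into $\Omega=\prod k_i/\cU$. Thus $\delta(X_\Omega,\D_\Omega)=\delta(\eta)$.

(1) Given $\e>0$, choose divisorial valuations $v_i$ on $X_{k_i}$ with $T(v_i)=1$ and $A(v_i)\le(\delta(i)+\e)S(v_i)$. Propositions \ref{p:limit} and \ref{p:AS} give $\delta(\eta)\le\lim_\cU\delta(i)+\e$. Hence $\delta(\eta)\le\lim_\cU\delta(i)$.

(2) By the last inequality, there is $\kappa>0$ with $\kappa(X_{k_i},\D_{k_i})\ge\kappa$ for $\cU$-almost all $i$. Discard the other indices. Let $l$ and $m$ be the uniform constants of Section 6. After enlarging the $k_i$, Corollary \ref{c:min} gives minimizers $v_i$ on $X_{k_i}$, with exact coordinates defined by sections $s_0^{(i)},\dots,s_n^{(i)}\in R_l(k_i)$. Choose a basis $(b_j^{(i)})_j$ of $R_m(k_i)$ adapted to $v_i$.

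Since $l$ and $m$ are independent of $i$, these data define sections $s_0,\dots,s_n\in R_l(\Omega)$ with $[s]\ne0$, and a basis $(b_j)$ of $R_m(\Omega)$. For nonzero $f=(f^{(i)})\in R(\Omega)$, let $\bv(f)$ be the class of $(v_i(f^{(i)}))_i$ in the ordered group $\R^I/\cU$. This defines a nontrivial valuation of $\Omega(X_\Omega)/\Omega$. Conditions (a) and (b) of Lemma \ref{l:mono} pass from the $v_i$ to $\bv$; for (b), use \eqref{e:bracket}.

Apply that lemma to $\Phi=\{s_0,\dots,s_n,[s],b_1,\dots,b_{N_m}\}$. Represent $(\bv(y_1),\dots,\bv(y_\mu))$ by vectors $\alpha^{(i)}\in\R^\mu_{>0}$. For almost all $i$ we have $V_{\alpha^{(i)}}(f)=v_i(f^{(i)})$ for all $f\in\Phi$. By exactness and \eqref{e:bracket}, it follows that
\begin{equation}\label{e:transfer}
A(V_{\alpha^{(i)}})=A(v_i),\qquad V_{\alpha^{(i)}}(b_j)=v_i(b_j^{(i)})\quad\text{for all }j.
\end{equation}

Let $\Lambda'\subset\Omega$ be a finitely generated $\Lambda$-algebra such that $(b_j)$ is a basis of $R_m(\Lambda')$. Choose representatives in $\prod k_i$ for its generators. Since $\Lambda'$ is finitely presented, for almost all $i$ their $i$-th entries define a $\Lambda$-algebra map $\Lambda'\to k_i$ that sends $b_j$ to $b_j^{(i)}$. Fix such an $i$ for which \eqref{e:transfer} holds.

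Extend $\Lambda'\to k_i$ to a place of $\Omega$ with values in $k_i$. Adjoin variables that map to a transcendence basis of $k_i$ over the residue field, and pass to the algebraic closure. This gives a valuation ring $O\supset\Lambda'$ with residue field $k_i$ and algebraically closed fraction field $F\supset\Omega$.

View $V=V_{\alpha^{(i)}}$ as a monomial valuation on $X_F$. It has linear growth because $\delta(\eta)>0$. Let $\chi$ be its reduction to $R(k_i)$. By \S\ref{ss:spec} and \eqref{e:transfer}, $\chi$ is $A(v_i)$-admissible, $S(\chi)=S(V)$, and $\chi(b_j^{(i)})\ge v_i(b_j^{(i)})$. The basis $(b_j^{(i)})$ is adapted to $v_i$, so $\chi\ge v_i$ on $R_m(k_i)$. Theorem \ref{t:rigid} gives $S(V)\ge S(v_i)$. Therefore
\[
\delta(\eta)\le\frac{A(V)}{S(V)}\le\frac{A(v_i)}{S(v_i)}=\delta(i)\le\delta(\eta).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:B}]
We may assume $T$ is affine. The data in \S\ref{ss:fam} are finitely presented. By \cite[\S\S8, 9 and 11.2.6]{EGA}, the family is the pullback of a family of Fano pairs over an affine scheme of finite type over $\Z$. Since $\delta$ is invariant under field extensions, we may assume $T$ is such a scheme. In particular, $T$ is Jacobson.

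For $a\in\R$, the set $Z=\{t\mid\delta(t)\le a\}$ is stable under specialization. So the closed points of $T$ that lie in $Z$ are dense in $\overline Z$. By Proposition \ref{p:generic}.1, the generic point of each component of $\overline Z$ lies in $Z$. Hence $Z$ is closed, and $\delta$ is lower semicontinuous.

For constructibility, by Noetherian induction it suffices to take $T$ integral and show that $\min\{c,\delta\}$ is constant on a nonempty open set. Let $I$ be the set of closed points with $\delta(i)<\min\{c,\delta(\eta)\}$. By Proposition \ref{p:generic}.2, $I$ is not dense. Every point $t\notin\overline I$ specializes to a closed point outside $\overline I$. Thus $\min\{c,\delta(\eta)\}\le\delta(t)\le\delta(\eta)$ on $T\setminus\overline I$, as required.
\end{proof}

\section{Divisorial minimizers and openness}

To pass from a minimizer to a divisorial one, we apply Theorem \ref{t:rigid} to the midpoint of a geodesic between two valuations. Such geodesics were used in \cite{XZ21,BLXZ23}.

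\begin{proof}[Proof of Theorem \ref{t:C}]
In characteristic zero the statement is proved in \cite{LXZ22}, so assume $\operatorname{char}k>0$. By Corollary \ref{c:min}, over some algebraically closed $\Omega\supset k$ there is a minimizer $v$ with exact coordinates $s_i/s_0$ of degree $l$. Let $m$ be as in Theorem \ref{t:rigid}. Apply Lemma \ref{l:mono} to $v$, with $\Phi$ consisting of $s_0,\dots,s_n$, $[s]$, and a basis of $R_m(\Omega)$ adapted to $v$.

Let $\alpha=(v(y_j))_j$. Choose $\alpha'\in\Q_{>0}^\mu$ so close to $\alpha$ that $\alpha''=2\alpha-\alpha'$ has positive entries. Put $V'=V_{\alpha'}$ and $V''=V_{\alpha''}$. Then $V'$ is divisorial and $V'+V''=2v$ on $\Phi$. By exactness and \eqref{e:bracket}, $A(V')+A(V'')=2A(v)$.

Define a filtration by
\[
\chi(f):=\sup\Big\{\min_j\tfrac12\big(V'(f_j)+V''(f_j)\big)\ \Big|\ f=\sum_j f_j\Big\},
\]
where the $f_j$ have the same degree as $f$. In each degree, choose a basis adapted to both $V'$ and $V''$. It is adapted to $\chi$, and $\chi=(V'+V'')/2$ on its members. So $2S(\chi)=S(V')+S(V'')$.

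Expanding $f_1,\dots,f_N$ in such a basis writes $[f_1,\dots,f_N]_j$ as a linear combination of products of $r$ Wronskians of basis elements. Each product lies in $R(\Omega)$, and each Wronskian satisfies \eqref{e:adm} for both $V'$ and $V''$. Averaging these inequalities shows that $\chi$ is $A(v)$-admissible. Also $\chi\ge v$ on $R_m(\Omega)$, by the choice of $\Phi$. Theorem \ref{t:rigid} now gives
\[
A(V')+A(V'')=2\delta S(v)\le\delta S(V')+\delta S(V'').
\]
By Proposition \ref{p:AS}, $A(V')=\delta S(V')$.

The corresponding divisor $E'$ over $X_\Omega$ is defined over a finitely generated $k$-subalgebra of $\Omega$. Its specialization at a general closed point is a prime divisor $E$ over $X$ with $A(E)=A(E')$. For all degrees and all $\lambda$, the space of sections vanishing to order at least $\lambda$ along $E'$ specializes to a space of the same dimension vanishing to order at least $\lambda$ along $E$. Hence $S(E)\ge S(E')$, and $A(E)/S(E)=\delta$.
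\end{proof}

\begin{proof}[Proof of Theorem \ref{t:A}]
By Theorem \ref{t:B}, $\min\{1,\delta\}$ takes finitely many values on $T$. So $\{\delta\ge1\}=\{\delta>1-\e\}$ for some $\e>0$, and this set is open by lower semicontinuity. This proves (1).

The set $\{\delta>1\}$ is also open. A K-stable pair has $\delta\ge1$, and Theorem \ref{t:C} excludes $\delta=1$. This proves (2).
\end{proof}

\end{document}
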